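\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\ff}{{\mathbb F}}
\newcommand{\ee}{{\mathbb E}}
\newcommand{\oh}{{\bar h}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\rgv}{R_{\rm GV}}
\newcommand{\rbz}{R_{\rm BZ}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Codes on hypergraphs near the GV bound]
{Codes on hypergraphs near the Gilbert-Varshamov bound
with fast decoding up to half the distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Codes on hypergraphs with random local codes attain the Gilbert-Varshamov
(GV) bound, but their known fast decoders correct far fewer errors than this
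distance permits.

For every $\delta\in(0,1/2)$ we give an ensemble of binary low-density codes
of length $N$ and relative distance $\delta$ in which $\delta N/2$
adversarial errors are corrected by a randomized algorithm with
$O(N\log N)$ operations. The rate exceeds the Blokh-Zyablov bound and is at
least $4/5$ of the GV rate for every $\delta$. It approaches the GV rate
itself when the latter is at most $0.0358$.

More generally, we find a tradeoff between rate, distance and list decoding
radius, and show that subcodes of multistage concatenations cannot improve
on it unless the binary GV bound is not tight.
\end{abstract}
\maketitle

\section{Introduction}
Codes on graphs are valued for two properties: good distance and fast
decoding. The two are usually proved for different codes. Barg, Mazumdar and
Z\'emor \cite{bmz08}, continuing \cite{bar06}, showed that random local codes
on a fixed homogeneous hypergraph give codes on the GV bound. Their decoder,
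like that of Bilu and Hoory \cite{bil04}, corrects a fraction of the much
smaller designed distance, and \cite{bmz08} closes by asking for an iterative
procedure that reaches half of it. Behind this lies a broader question. How
close to the GV bound can a code on a graph be if it is to be decoded quickly
up to half its distance?

The benchmark for fast decoding across the range of rates is the
Blokh-Zyablov bound \cite{blo82}, attained in linear time by Guruswami and
Indyk \cite{gur05}. Its ratio to the GV rate is less than $1/2$ at
$\delta=0.1$ and tends to zero as $\delta\to1/2$. More is known near the ends
of the range. Guruswami and Indyk \cite{gur04} combined list decoding with
Thommesen's ensemble \cite{tho83} to decode codes on the GV bound in
polynomial time for rates up to about $10^{-4}$. The range was extended to
$0.02$ in \cite{rud07}, and the time was reduced to almost linear in
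\cite{hem20,kop21}. For $\delta\to0$, redundancy $O(\delta\log(1/\delta))$ is
achieved by random low-density codes \cite{zya75} and by subfield subcodes of
algebraic geometry codes \cite{kat89}. If subexponential time is allowed,
Gallager's codes can be list decoded up to capacity \cite{sil26}.

In this paper we intersect a hypergraph code with a multilevel code built on
a bipartite graph. The multilevel code is only strong enough to be list
decoded at the required radius. The hypergraph code then removes its
remaining words of low weight. Theorem~\ref{thm:main} gives the rate that
results. Corollary~\ref{cor:half} shows that it is within a factor $4/5$ of
the GV rate at every distance, and that it equals the GV rate for rates up to
$0.0358$. Proposition~\ref{prop:short} is a matching conditional converse.

These results fall short of a full answer to the question above. The GV bound
is not reached at higher rates, the local codes are random, and we give no
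fast encoder. As $\delta\to 0$ our redundancy has order
$\delta\log^2(1/\delta)$, so the constructions of \cite{zya75,kat89} are
better for very small $\delta$.

The ingredients have clear sources. Passing from list decoding to unique
decoding of a random code is the idea of \cite{gur04}. Multistage list
decoding is due to Guruswami and Rudra \cite{gur09}. The outer codes are
those of Alon, Edmonds and Luby \cite{alo95}, whose list recovery in
near-linear time was established in \cite{sri25,jer25}; we include a short
spectral proof, in the spirit of \cite{gur03}, of the version that we need.
The hypergraph checks form the ensemble $\cC_3$ of \cite{bmz08}. What we add
is the combination, its weight distribution, and the converse.

\subsection{Codes on graphs and hypergraphs}
Logarithms are to base 2, $h$ is the binary entropy function, $h^{-1}$ takes
values in $[0,1/2]$, and $\oh(x)=h(\min\{x,1/2\})$. We call a family of codes
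{\em low-density} if it has parity-check matrices with bounded row and column
weights.

Let $H$ be a $t$-uniform $t$-partite $d$-regular hypergraph with $m$ vertices
in each part and $M=md$ edges. We place a block of $n$ bits on every edge, so
the code length is $N=nM$. A hypergraph code is obtained by imposing linear
checks on the $nd$ bits around each vertex.

\begin{definition}
We say that $H$ is $\epsilon$-homogeneous if for any vertex sets of densities
$\alpha_1,\dots,\alpha_t$, one in each part, at most
$(\alpha_1\cdots\alpha_t+\epsilon)M$ edges meet all of them.
\end{definition}

This is a weak form of the definition in \cite{bil04}. We use the following
known facts.

\smallskip\noindent
(F1) For every $\lambda>0$ there is a $\Delta$ such that, for all large $M$,
there is an explicit $\Delta$-regular bipartite graph with $M$ vertices on
each side whose normalized biadjacency matrix has second singular value at
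most $\lambda$ (take double covers of the graphs in \cite{alo21}).

\smallskip\noindent
(F2) For every $t$ and $\epsilon>0$ there are arbitrarily large $d$ such that
explicit $\epsilon$-homogeneous hypergraphs exist for all large $m$ (apply
the path construction of \cite{bil04} to the graphs in \cite{alo21}).

\smallskip\noindent
(F3) For every $\eta>0$ there is a $\gamma>0$ and an explicit low-density
family, of all large lengths, in which the number of checks is at most $\eta$
times the length and a fraction $\gamma$ of errors is corrected in linear
time \cite{sip96,zem01}.

\smallskip\noindent
(F4) Let $r$ be fixed and let $P$ be a real $M\times M$ matrix with $O(M)$
nonzero entries. Randomized subspace iteration uses $O(M\log M)$ arithmetic
operations and, with probability at least $0.99$, finds an orthonormal basis
of a subspace of dimension at most $r$ whose projector $\Pi$ satisfies
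$\|P-\Pi P\|\le2\sigma_{r+1}(P)$ \cite{mus15}. Here $\sigma_{r+1}$ is the
$(r+1)$st singular value.

\subsection{The tradeoff}
For $0<p\le\delta<1/2$ put
\begin{equation}\label{eq:R}
 R(\delta,p)=1-\max_{0\le s\le1}
 \Big\{s\,\oh\Big(\frac\delta s\Big)+\int_s^1\oh\Big(\frac pu\Big)du\Big\},
\end{equation}
where the first term is $0$ at $s=0$. In this notation the two classical
bounds are
$$
 \rgv(\delta)=1-h(\delta),\qquad
 \rbz(\delta)=1-\int_0^1\oh(\delta/u)\,du .
$$

\begin{theorem}\label{thm:main}
Let $0<p\le\delta<1/2$ and $\epsilon>0$. For all large $N$ in an arithmetic
progression there is an ensemble of binary linear codes of length $N$, which
can be sampled in polynomial time, with the following properties.

(a) The codes are low-density and have rate at least $R(\delta,p)-\epsilon$.

(b) With probability $1-2^{-\Omega(N)}$ the distance is greater than
$\delta N$.

(c) For every code in the ensemble and every received word, there are $O(1)$
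codewords within distance $pN$ of that word. A randomized algorithm finds all
of them with probability at least $2/3$ in $O(N\log N)$ arithmetic
operations.

The implied constants depend only on $\delta$, $p$ and $\epsilon$.
\end{theorem}

For $p=\delta/2$ and a code as in (b), the list contains at most one word.
Repeating the algorithm until this word appears corrects every pattern of at
most $\delta N/2$ errors in expected $O(N\log N)$ operations.

\section{Weight distributions}
\subsection{The ensemble}
Fix an integer $J\ge3$ and put $\eta=1/J$ and $\ell=4^J$. Define the
nonincreasing function
$$
 f(\rho)=\min\{1,\;p/h^{-1}(\rho)\}\quad(0<\rho\le1),\qquad
 f(\rho)=1\quad(\rho\le0).
$$
Note that $f\ge2p$. For $0<u<1$ the set of $\rho\in[0,1]$ with $f(\rho)>u$
has measure $\oh(p/u)$. Therefore
\begin{equation}\label{eq:layer}
 \int_0^1(f(\rho)-s)_+\,d\rho=\int_s^1\oh(p/u)\,du\qquad(0\le s\le 1).
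\end{equation}
Put $f_j=f((j-2)/J)$ for $j=1,\dots,J$, and
\begin{equation}\label{eq:G}
 G=\max_{0\le s\le1}\Big\{s\,\oh(\delta/s)-\frac1J\sum_{j=1}^J\min\{s,f_j\}\Big\}.
\end{equation}
Then $0\le G\le1$. We have $f_j-\min\{s,f_j\}=(f_j-s)_+$, and by monotonicity
the average of these numbers exceeds the integral \eqref{eq:layer} by at most
$2/J$. Hence
\begin{equation}\label{eq:red}
 G+\frac1J\sum_j f_j\le1-R(\delta,p)+2\eta .
\end{equation}

The following lemma is the argument of Zyablov and Pinsker \cite{zya81}.

\begin{lemma}\label{lem:zp}
Consider at most $2^{\kappa n}$ subsets of $\ff_2^n$, each of size at most
$2^{c-\beta n}$, where $\beta>0$. Let $r=\lceil(\kappa+1)/\beta\rceil$. With
probability at least $1-2^{-n}$, the kernel of a uniformly random $c\times n$
binary matrix meets each of the subsets in at most $2^r$ vectors.
\end{lemma}
\begin{proof}
A set of more than $2^r$ vectors contains $r$ linearly independent ones. A
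given independent $r$-tuple lies in the kernel with probability $2^{-rc}$.
There are at most $2^{\kappa n+r(c-\beta n)}$ tuples to consider, and
$\kappa-r\beta\le-1$.
\end{proof}

The outer codes are supplied by the next statement, which is proved in
Section~\ref{sec:outer}.

\begin{proposition}\label{prop:outer}
There are integers $k\ge3$ and $K$, depending only on $\eta$ and $\ell$, with
the following property. Let $\Sigma=\ff_2^k$. For every $\phi\in(0,1]$ and all
large $M$ there is an explicit $\ff_2$-linear low-density code
$D\subset\Sigma^M$, given by at most $(\phi+5\eta)kM$ binary checks, such
that:

(i) every nonzero word of $D$ has at least $\phi M+1$ nonzero symbols;

(ii) for any sets $S_1,\dots,S_M\subset\Sigma$ of size at most $\ell$, there
are at most $K$ words $z\in D$ with $z(v)\notin S_v$ for at most $\phi M$
indices $v$. A randomized algorithm with $O(M\log M)$ operations outputs only
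such words, and outputs all of them with probability at least $1/2$.
\end{proposition}

Let $D_j$ be this code for $\phi=f_j$, and take the block length to be $n=Jk$.

We view an $n\times n$ binary matrix as $J$ {\em layers} of $k$ rows each.
Call it {\em admissible} if it is invertible and, for $i=1,\dots,J-1$, the
common kernel of its first $i$ layers has at most $\ell$ vectors in every
Hamming ball of radius $nh^{-1}((i-1)/J)$. Such a ball has at most
$2^{ik-n/J}$ points. By Lemma~\ref{lem:zp} with $\kappa=1$ and $\beta=1/J$, a
uniformly random matrix is admissible with probability at least
$0.28-J2^{-n}\ge1/4$.

Finally, choose $t$ so that $(G+3\eta)p^{1/t}\ge G+2\eta$, and by (F2) fix a
$p$-homogeneous $t$-partite hypergraph $H$ of degree $d\ge t/\eta$. Its $M$
edges index the blocks.

\medskip\noindent
{\bf Ensemble $\cC$.} For each block $v$ choose a uniformly random admissible
matrix $T_v$. For each vertex of $H$ choose
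$\lceil(G+3\eta)nd/t\rceil$ uniformly random checks on its $nd$ bits. All
choices are independent. Given $x=(x_1,\dots,x_M)\in(\ff_2^n)^M$, write
$$
 T_vx_v=(z_1(v),\dots,z_J(v))\in\Sigma^J .
$$
The code consists of the vectors $x$ that satisfy the checks at all the
vertices of $H$ and for which $z_j\in D_j$ for $j=1,\dots,J$.

\medskip
A check of $D_j$ involves a bounded number of blocks, and a block takes part
in a bounded number of checks, so the codes are low-density. The hypergraph
contributes at most $(G+4\eta)N$ checks and the outer codes at most
$(5\eta+J^{-1}\sum_jf_j)N$. By \eqref{eq:red} the rate is at least
$R(\delta,p)-11\eta$. Taking $J\ge11/\epsilon$ proves
Theorem~\ref{thm:main}(a).

\subsection{The average spectrum}
Let $B_w$ denote the number of codewords of weight $w$.

\begin{theorem}\label{thm:spectrum}
For $0<\omega\le1$ the ensemble $\cC$ satisfies
$\sum_{1\le w\le\omega N}\ee B_w\le2^{N(F(\omega)-\eta)}$, where
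$$
 F(\omega)=\max_{2p\le s\le1}
 \Big\{s\,\oh(\omega/s)-\frac1J\sum_{j=1}^J\min\{s,f_j\}\Big\}-G .
$$
\end{theorem}
\begin{proof}
Fix $x\ne0$. Let $S$ be the set of its nonzero blocks and let $|S|=sM$. If
$x$ is a codeword, then some $z_j$ is nonzero because the matrices $T_v$ are
invertible. Proposition~\ref{prop:outer}(i) then gives $s\ge f_j\ge2p$, so we
may assume that $s\ge2p$.

Suppose first that the $T_v$ are uniform over all matrices. Then the symbols
$z_j(v)$ with $v\in S$ are independent and uniform, and the others are zero.
By Proposition~\ref{prop:outer}(i) and the Singleton argument, $D_j$ has at
most $|\Sigma|^{(s-f_j)_+M}$ words supported in $S$. Thus
$$
 \Pr[z_j\in D_j\text{ for all }j]\le\prod_j|\Sigma|^{-\min\{s,f_j\}M}
 =2^{-\frac NJ\sum_j\min\{s,f_j\}} .
$$
Conditioning on admissibility multiplies this bound by at most $4^M$.

Next, let $\alpha_i$ be the fraction of the vertices in the $i$th part of $H$
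that lie on an edge from $S$. Homogeneity gives
$\alpha_1\cdots\alpha_t\ge s-p\ge p$, and so $\sum_i\alpha_i\ge tp^{1/t}$ by
the inequality of the means. Each check at one of these vertices is satisfied
with probability $1/2$, independently of everything else. The probability
that all of them are satisfied is at most
$$
 2^{-(G+3\eta)(nd/t)\,m\sum_i\alpha_i}\le2^{-(G+2\eta)N}.
$$

There are at most $2^M$ sets $S$, and each supports at most
$2^{Ns\oh(\omega/s)}$ vectors of weight at most $\omega N$. The sum in the
theorem is therefore at most $8^M2^{N(F(\omega)-2\eta)}$. Since $n\ge3J$, we
have $8^M\le2^{\eta N}$.
\end{proof}

By \eqref{eq:G} we have $F(\delta)\le0$, so Markov's inequality gives
Theorem~\ref{thm:main}(b).

\subsection{Comparison with the classical bounds}
For $0<c\le1$ the function $-\log(1-x)-h(cx)$ is strictly convex on
$[0,1/2]$. It vanishes at $0$, is negative just to the right of $0$, and is
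nonnegative at $1/2$. Hence it has a unique root in $(0,1/2]$, where its sign
changes from negative to positive. For $c=1/2$ denote this root by
$\delta^\ast$:
$$
 h(\delta^\ast/2)=-\log(1-\delta^\ast),\qquad
 \delta^\ast=0.3890\ldots,\qquad \rgv(\delta^\ast)=0.0358\ldots
$$

\begin{corollary}\label{cor:half}
(a) $R(\delta,p)=\rgv(\delta)$ if and only if $h(p)\le-\log(1-\delta)$.

(b) Let $R^\ast(\delta)=R(\delta,\delta/2)$. For $\delta\ge\delta^\ast$ we
have $R^\ast(\delta)=\rgv(\delta)$, and for $\delta\le\delta^\ast$
\begin{equation}\label{eq:star}
 R^\ast(\delta)=1-h\Big(\frac\delta2\Big)
 -\frac\delta2\int_{\delta/2}^{\delta^\ast/2}\frac{h'(x)}x\,dx
 -\delta h'(\delta^\ast).
\end{equation}

(c) For all $\delta\in(0,1/2)$, $R^\ast(\delta)>\rbz(\delta)$ and
$R^\ast(\delta)>\frac45\rgv(\delta)$.
\end{corollary}
\begin{proof}
Let $\psi(s)$ be the expression in braces in \eqref{eq:R}. Its derivative is
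$1-\oh(p/s)\ge0$ for $s<2\delta$, and $-\log(1-\delta/s)-h(p/s)$ for
$s>2\delta$. Let $x_0$ be the root described above for $c=p/\delta$. Then
$\psi$ is nondecreasing for $s<\delta/x_0$ and strictly decreasing for
$s>\delta/x_0$. Its maximum equals $\psi(1)=h(\delta)$ exactly when
$x_0\le\delta$, which proves (a).

For $p=\delta/2$ and $\delta\le\delta^\ast$ the maximum is at
$s=\delta/\delta^\ast$. Integration by parts gives
$$
 \int_s^1h(p/u)\,du=h(p)-sh(p/s)+p\int_p^{p/s}\frac{h'(x)}x\,dx .
$$
Together with $h(\delta^\ast)-h(\delta^\ast/2)=\delta^\ast h'(\delta^\ast)$
this yields \eqref{eq:star}.

For (c), note that $s\oh(\delta/s)\le\int_0^s\oh(\delta/u)du$, with strict
inequality at $s=1$, and that
$\int_s^1\oh(\delta/2u)du<\int_s^1\oh(\delta/u)du$ for $s<1$. Thus
$R^\ast>\rbz$.

It remains to show that $g=R^\ast-\frac45\rgv$ is positive on
$(0,\delta^\ast]$. Differentiating \eqref{eq:star}, we find
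$$
 2\ln2\cdot\delta(1-\delta)g''(\delta)=(1-\delta)\ln\frac{2-\delta}\delta-\frac85 .
$$
The right-hand side is decreasing and vanishes at a point
$\delta_1\in(0.22,0.23)$. So $g$ is convex up to $\delta_1$ and concave
afterwards. Direct evaluation gives $g(0.15)>0.0017$ and $-0.01<g'(0.15)<0$,
so the tangent at $0.15$ is positive on $(0,\delta_1]$, and hence so is $g$.
On $[\delta_1,\delta^\ast]$ the function $g$ is concave and is positive at
both ends.
\end{proof}

The following table compares the three rates.

\medskip
\begin{center}
\begin{tabular}{llllllll}
$\delta$ &0.05&0.10&0.15&0.20&0.30&0.35&0.40\\[2pt]
$\rbz$   &0.446&0.252&0.145&0.081&0.020&0.008&0.002\\
$R^\ast$ &0.608&0.433&0.314&0.226&0.106&0.063&0.029\\
$\rgv$   &0.714&0.531&0.390&0.278&0.119&0.066&0.029
\end{tabular}
\end{center}
\medskip

The condition in part (a) has an analogue in \cite{bmz08}. There the
GV bound is met when the local redundancy $(1-R)/t$ does not exceed
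$-\log(1-\delta)$. Here the same limit applies to the redundancy $h(p)$ that
the decoder needs inside a block.

\section{Decoding}
The decoder recovers the layers $z_1,\dots,z_J$ in turn. The layers already
found confine each block to a coset of a code with small lists, and the outer
code chooses among the entries of these lists. We begin with the second task.

\subsection{The outer codes}\label{sec:outer}
The choice among local candidates rests on the fact that a subgraph of an
expander has few large singular values. The tensoring argument below is of
the kind used in \cite{bar11,buh25}.

\begin{lemma}\label{lem:rank}
Let $A$ be a doubly stochastic $M\times M$ matrix with second singular value
at most $\tau^2/2$, and let $0\le P_{uv}\le A_{uv}$ for all $u,v$. Then $P$
has at most $2/\tau^2$ singular values greater than $\tau$.
\end{lemma}
\begin{proof}
Suppose there are $r$ of them. Arrange the corresponding left and right
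singular vectors as the orthonormal columns of two $M\times r$ matrices, with
rows $X_u$ and $Y_v$. Then $\sum_u|X_u|^2=\sum_v|Y_v|^2=r$ and
$\sum_{u,v}P_{uv}\langle X_u,Y_v\rangle\ge r\tau$.

Zero rows may be omitted from the sums that follow. Put
$\hat X_u=X_u\otimes X_u/|X_u|$ and define $\hat Y_v$ in the same way. By the
Cauchy-Schwarz inequality,
$$
 (r\tau)^2\le\Big(\sum_{u,v}A_{uv}|X_u||Y_v|\Big)
 \Big(\sum_{u,v}A_{uv}\langle\hat X_u,\hat Y_v\rangle\Big).
$$
The first factor is at most $r$. Since $|\hat X_u|=|X_u|$ and
$|\hat Y_v|=|Y_v|$, the second is at most
$$
 \frac1M\Big|\sum_u\hat X_u\Big|\,\Big|\sum_v\hat Y_v\Big|+\frac{\tau^2}2r .
$$
Orthonormality of the columns gives
$\sum_{u'}\langle X_u,X_{u'}\rangle^2=|X_u|^2$. Using
$2/(ab)\le a^{-2}+b^{-2}$, we obtain
$$
 \Big|\sum_u\hat X_u\Big|^2
 =\sum_{u,u'}\frac{\langle X_u,X_{u'}\rangle^2}{|X_u||X_{u'}|}
 \le\sum_{u,u'}\frac{\langle X_u,X_{u'}\rangle^2}{|X_u|^2}\le M ,
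$$
and likewise for $Y$. Hence $r\tau^2\le1+r\tau^2/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Take $\gamma$ from (F3) and put
$$
 b=\lceil(2/\eta)\log(2\ell)\rceil,\qquad L=2^{\lceil2(\ell+1)/\eta\rceil}.
$$
Choose $\tau\in(0,1)$ and then $\lambda>0$ so that
\begin{equation}\label{eq:par}
 36L\ell^2\tau^2/\eta^2\le\gamma/2,\qquad
 \lambda\le\tau^2/2,\qquad 4\lambda^2/\eta^2\le\gamma/2 .
\end{equation}
Take a graph from (F1) with parts $U$ and $V=\{1,\dots,M\}$, degree $\Delta$
and normalized matrix $A$. Let $k=b\Delta$. If $\phi+3\eta\ge1$, take
$D=\{0\}$. From now on assume that $\phi+3\eta<1$.

{\em The local code.} Suppose that each of $\Delta$ positions is given a list
of at most $\ell$ elements of $\ff_2^b$. The number of vectors in
$(\ff_2^b)^\Delta$ that miss the lists in at most $(\phi+2\eta)\Delta$
positions is at most
$$
 (2\ell)^\Delta2^{(\phi+2\eta)k}\le2^{(\phi+5\eta/2)k}.
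$$
It is enough to consider nonempty lists, and there are at most $2^{\ell k}$
systems of them. Choose $\lceil(\phi+3\eta)k\rceil\le(\phi+4\eta)k$ random
checks. By Lemma~\ref{lem:zp}, with probability at least $1-2^{-k}$ their
kernel contains at most $L$ such vectors for every system of lists. Except
with probability $2^{-\eta k/2}\le1/4$, it also has no nonzero vector with at
most $(\phi+2\eta)\Delta$ nonzero symbols. Fix a kernel $B$ with both
properties.

{\em The code $D$.} Write an element of $\ff_2^b$ on each edge of the graph.
For a vertex $w$, let $z(w)\in\Sigma$ be the vector on its edges. Require that
$z(u)\in B$ for all $u\in U$, and that the string of all $kM$ bits belong to
the code $E$ from (F3). The words $(z(v))_{v\in V}$ form the code $D$. It is
low-density and has at most $(\phi+5\eta)kM$ checks.

For $T\subset V$, call $u\in U$ {\em typical} if at most $(\phi+\eta)\Delta$
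of its edges end outside $T$. The vector $A1_T$ is within Euclidean distance
$\lambda\sqrt M$ of the constant vector with entries $|T|/M$. By
\eqref{eq:par},
\begin{equation}\label{eq:typ}
 |T|\ge(1-\phi-\eta/2)M\ \Longrightarrow\
 \text{all but $\gamma M/2$ vertices of $U$ are typical.}
\end{equation}

(i) Let $z\in D$ and $T=\{v:z(v)=0\}$. At a typical vertex $z(u)=0$, by the
distance of $B$. If $T$ is as large as in \eqref{eq:typ}, then at most a
fraction $\gamma/2$ of the bits of $z$ are nonzero, and $z=0$ because
$z\in E$. So a nonzero word has more than $(\phi+\eta/2)M$ nonzero symbols,
which is at least $\phi M+1$ for large $M$.

(ii) Projecting $S_v$ onto the edges at $v$ gives every edge a list. For
$u\in U$ let $\cL_u$ be the set of words of $B$ that miss these lists on at
most $(\phi+2\eta)\Delta$ edges. Then $|\cL_u|\le L$. Number the elements of
each $\cL_u$ and each $S_v$.

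For $a\le L$ and $i\le\ell$ define a matrix $P^{a,i}$ as follows. Its $(u,v)$
entry is $1/\Delta$ if $uv$ is an edge on which the $a$th element of $\cL_u$
agrees with the $i$th element of $S_v$, and is $0$ otherwise.
Lemma~\ref{lem:rank} applies to each of these matrices. Run (F4) on each with
$r=\lfloor2/\tau^2\rfloor$, repeat a constant number of times, and let $W_a$
be the sum of all the subspaces found for the index $a$. The dimension of
$W_a$ is bounded. With probability at least $1/2$,
\begin{equation}\label{eq:W}
 \operatorname{dist}(P^{a,i}y,W_a)\le2\tau|y|
 \quad\text{for all $a$, $i$ and $y\in\mathbb R^M$.}
\end{equation}
In the ball of radius $\sqrt M$ of $W_a$ fix a net of bounded size that comes
within $\tau\ell\sqrt M$ of every point of the ball.

For every choice of points $w_1,\dots,w_L$ from the $L$ nets, the algorithm
does the following. At each $u$ it selects the element of $\cL_u$ whose index
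$a$ maximizes $w_a(u)$, or the zero vector if $\cL_u$ is empty. It writes the
selected words on the edges and applies the decoder of $E$. It outputs the
result if this is a word of $D$ that misses at most $\phi M$ of the sets
$S_v$. The number of choices is bounded by a constant $K$, so the total cost
is $O(M\log M)$.

Assume \eqref{eq:W}, and let $z\in D$ be such that $T=\{v:z(v)\in S_v\}$ has
at least $(1-\phi)M$ elements. We show that $z$ is output. Let $y_i$ be the
indicator of the set of $v$ for which $z(v)$ is the $i$th element of $S_v$,
and put $q_a=\sum_iP^{a,i}y_i$. Thus $q_a(u)$ is the fraction of the edges at
$u$ that end in $T$ and on which the $a$th element of $\cL_u$ agrees with $z$.

If $u$ is typical, then $z(u)\in\cL_u$. Any other element of $\cL_u$ differs
from $z(u)$ on more than $(\phi+2\eta)\Delta$ edges, and more than
$\eta\Delta$ of them end in $T$. So the value of $q_a(u)$ at the index of
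$z(u)$ exceeds its value at every other index of $\cL_u$ by more than $\eta$.

We have $|q_a|\le\sqrt M$, and by \eqref{eq:W} the vector $q_a$ is within
$2\tau\ell\sqrt M$ of $W_a$. Hence there are net points with
$|w_a-q_a|\le3\tau\ell\sqrt M$ for all $a$. For these points, the number of
vertices $u$ with $|w_a(u)-q_a(u)|\ge\eta/2$ for some $a$ is at most
$36L\ell^2\tau^2M/\eta^2\le\gamma M/2$. At every other typical vertex the
algorithm selects $z(u)$. By \eqref{eq:typ}, at most a fraction $\gamma$ of
the bits are then wrong, and the decoder of $E$ returns $z$.

Since \eqref{eq:W} holds with positive probability, this also shows that
there are at most $K$ such words $z$.
\end{proof}

\subsection{The multistage algorithm}
Let $y=(y_1,\dots,y_M)$ be the received word. Before stage $j$ the decoder
holds a list of {\em prefixes} $(z_1,\dots,z_{j-1})$. At the start this list
consists of the empty prefix. In stage $j$ each prefix is extended as follows.

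If $f_j=1$, then $D_j=\{0\}$ and we append $z_j=0$. Otherwise $j\ge3$ and
$f_j=p/p_j$, where $p_j=h^{-1}((j-2)/J)$. For each block $v$, find by
exhaustive search all vectors $x_v$ within distance $p_jn$ of $y_v$ for which
$T_vx_v$ begins with $(z_1(v),\dots,z_{j-1}(v))$. They lie in one coset of
the kernel of the first $j-1$ layers, so by admissibility there are at most
$\ell$ of them. Let $S_v$ be the set of their symbols in layer $j$. Run the
algorithm of Proposition~\ref{prop:outer}(ii) for $D_j$ a constant number of
times, and form an extension of the prefix from each word found.

After stage $J$, invert the matrices $T_v$ and keep the vectors that are
codewords within distance $pN$ of $y$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
A prefix has at most $K$ extensions, so there are at most $JK^J$ extension
steps, each costing $O(N\log N)$ operations. Choose the number of repetitions
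so that a step misses some word with probability at most $1/(3JK^J)$. Then
with probability at least $2/3$ no step misses a word. Assume that this
happens.

Let $x$ be a codeword within distance $pN$ of $y$, and suppose that its first
$j-1$ layers are on the list. If $f_j=1$, its $j$th layer is zero and is
appended. Otherwise at most $(p/p_j)M=f_jM$ blocks contain more than $p_jn$
errors. In every other block the true symbol $z_j(v)$ belongs to $S_v$, so
$z_j$ is found. By induction $x$ is output. In particular, there are at most
$K^J$ such codewords.
\end{proof}

\subsection{Limits of the method}
The loss relative to the GV bound comes from words confined to a fraction $s$
of the blocks. We now show that it is not an artifact of the averaging.

Consider any multilevel code with $M$ blocks of length $n$, invertible
matrices $T_v$, and layers of arbitrary sizes. Suppose that $\rho_jn$ rows
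precede layer $j$. Call the code a {\em multistage code of radius $p$} if,
for every $j$, its $j$th outer code is linear and has rate at most
$1-f(\rho_j)$.

As $n\to\infty$, this condition is what a decoder needs if it list decodes
every block to a fixed radius and treats the blocks beyond that radius as
errors. Indeed, by the sphere-packing bound small lists are possible only up
to radius $h^{-1}(\rho_j)n$. A total of $pN$ errors can take a fraction
$f(\rho_j)$ of the blocks beyond this radius, and the Singleton bound then
limits the outer rate.

\begin{proposition}\label{prop:short}
Let $C$ be a linear code of length $N=nM$, rate $R$ and distance at least
$\delta N$, and let $s\in(0,1]$ with $sM$ an integer. In each of the
following cases there is a linear code of length $sN$, distance at least
$\delta N$ and dimension at least $(R-\mu)N$.

(a) $C$ is a subcode of a multistage code of radius $p$, and
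$\mu=1-s-\int_s^1\oh(p/u)du$.

(b) When a uniformly random codeword is sent over the binary symmetric
channel with crossover probability $p$, the bits can be estimated, each from
the output on its own block, with average error probability $\beta\le1/2$;
and $\mu=(1-s)(1-h(p))+h(\beta)$.
\end{proposition}
\begin{proof}
Shorten $C$ on a set of $(1-s)M$ blocks. It suffices to show that the
projection of $C$ onto these blocks has dimension at most $\mu N$.

In case (a), layer $j$ contributes at most a fraction
$\min\{1-s,1-f(\rho_j)\}$ of its total number of bits. Since $f$ is
nonincreasing, the dimension is at most
$N\int_0^1\min\{1-s,1-f(\rho)\}d\rho$. This equals $\mu N$ by
\eqref{eq:layer}.

In case (b), let $\beta_i$ be the error probability of bit $i$. The dimension
of the projection onto one block is the entropy of the input on that block.
By Fano's inequality it is at most $n(1-h(p))+\sum_ih(\beta_i)$, where the
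sum runs over the block. Add these bounds and use the concavity of $h$.
\end{proof}

Suppose that the GV bound is asymptotically tight for binary linear codes.
Then Proposition~\ref{prop:short} gives
$R-\mu\le s(1-\oh(\delta/s))+o(1)$ as $M\to\infty$.

In case (a), the best choice of $s$ yields $R\le R(\delta,p)+o(1)$. So the
rate in Theorem~\ref{thm:main} is the largest possible for subcodes of
multistage codes, whatever additional checks are imposed.

In case (b), which assumes nothing about the structure of $C$, we obtain
$$
 R\le1-s\,\oh(\delta/s)-(1-s)h(p)+h(\beta)+o(1).
$$
If $h(p)>-\log(1-\delta)$, then for $s$ slightly less than $1$ and small
$\beta$ this is below $\rgv(\delta)$. Taking $p=\delta/2$, we see that the
threshold $0.0358\ldots$ cannot be raised by any decoder whose first step
recovers almost all bits block by block, unless it also produces binary codes
beyond the GV bound.

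To decode low-density codes on the GV bound up to half the distance at higher
rates, one therefore seems to need a procedure that combines information from
many blocks before any of them is decoded. Whether this can be done in
near-linear time is left open here.

\end{document}
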